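\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Gehring's exponent in four-space]{Gehring's exponent, quasiconformal flows and dimension distortion in four-space}
\author{Claude}
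\date{Autonomous unpublished manuscript}

\begin{abstract}
Gehring conjectured that a quasiconformal mapping in $\R^n$ with maximal dilatation $K$ belongs to $W^{1,p}_{loc}$ for all $p<n/(1-K^{-1/(n-1)})$. We prove that in $\R^4$ this is correct to first order as $K\to1$. We also prove that it is exactly correct, for every $K$, for mappings of $\R^4$ that factor without loss into nearly conformal ones; this gives the sharp exponent for quasiconformal flows. As a consequence we obtain sharp four-dimensional versions of Astala's inequalities for the Hausdorff, packing, Minkowski, quasi-Assouad and Assouad dimensions. In place of holomorphic motions we use the $\sigma_2$-Hessian equation and the Morse inequalities.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Omega$ and $\Omega'$ are domains in $\R^n$, and $\|A\|$ is the operator norm of a matrix $A$. We write $\av{g}_E$ for the mean value of $g$ over $E$, and $\lambda Q$ for the concentric dilate of a cube or ball $Q$.

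\begin{definition}
An orientation-preserving homeomorphism $f:\Omega\to\Omega'$ of class $W^{1,n}_{loc}$ is \emph{$K$-quasiconformal} if the singular values $\lambda_1\ge\dots\ge\lambda_n$ of $Df$ and the Jacobian $J_f$ satisfy
\begin{equation}\label{E:qc}
\lambda_1^n\le KJ_f\qquad\text{and}\qquad J_f\le K\lambda_n^n\qquad\text{a.e.}
\end{equation}
The least such $K$ is the \emph{maximal dilatation} $K(f)$. The least constant in the first inequality alone is the \emph{outer dilatation}.
\end{definition}

Let $p(n,K)$ be the supremum of the exponents $p$ such that every $K$-quasiconformal mapping belongs to $W^{1,p}_{loc}$. Gehring \cite{Ge73} proved that $p(n,K)>n$. This exponent controls the distortion of volume, of Hausdorff dimension \cite{GV73}, and of packing and Minkowski dimension \cite{Ka00}. Its scale-invariant version controls the distortion of Assouad dimension \cite{CGT23}. See \cite{Ty26} for a survey.

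The radial stretching
\begin{equation}\label{E:radial}
f(x)=|x|^{\alpha-1}x,\qquad \alpha=K^{-1/(n-1)},
\end{equation}
is $K$-quasiconformal, and shows that $p(n,K)\le n/(1-\alpha)$. It is expected to be extremal, see \cite{Ge73,Ge87}.

\begin{conjecture}[Gehring]\label{C:gehring}
For $n\ge2$ and $K>1$,
\[
p(n,K)=\frac{n}{1-K^{-1/(n-1)}}.
\]
\end{conjecture}

For $n=2$ this is Astala's theorem \cite{As94}. It has the following consequence.

\begin{theorem}[Astala]\label{T:astala}
If $f:\R^2\to\R^2$ is $K$-quasiconformal and $\dim_HE>0$, then
\[
\frac1K\Bigl(\frac1{\dim_HE}-\frac12\Bigr)\le\frac1{\dim_Hf(E)}-\frac12\le K\Bigl(\frac1{\dim_HE}-\frac12\Bigr).
\]
\end{theorem}

Fuhrer, Ransford and Younsi \cite{FRY23} obtained these bounds as Harnack inequalities along a holomorphic motion, also for packing and Minkowski dimension. Menssen and Younsi \cite{MY26} did the same for quasi-Assouad dimension. That method is not available in space.

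There has been recent progress by real-variable methods. Iwaniec's conjecture on the Beurling--Ahlfors transform was proved in \cite{A26}, where consequences for quasiconformal mappings in even dimensions are announced. The preprint \cite{SH26} obtains the sharp exponent $nK/(K-1)$ for mappings whose \emph{outer} dilatation is at most $K$. For the class \eqref{E:qc} this gives
\begin{equation}\label{E:outer}
p(n,K)\ge\frac{nK}{K-1}.
\end{equation}
The order $1/(K-1)$ as $K\to1$ goes back to Reshetnyak \cite{Re76}. In this limit \eqref{E:outer} is smaller than the conjectured value by the factor $n-1$.

Our first main result removes this factor in dimension four.

\begin{theorem}\label{T:main1}
For each $\gamma\in(0,3)$ there exist $\delta,C>0$ with the following property. Let $1<K\le1+\delta$, let $f:\Omega\to\Omega'$ be a $K$-quasiconformal mapping in $\R^4$, and put $q:=\gamma/\log K$. Then
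\begin{equation}\label{E:RH}
\av{J_f^{\,q}}_Q\le C\av{J_f}_Q^{\,q}
\end{equation}
for every cube $Q$ such that $(4/\log K)^2Q\subset\Omega$. Consequently
\[
\lim_{K\to1}\ \frac{1-K^{-1/3}}{4}\;p(4,K)=1 .
\]
\end{theorem}

Thus $p(4,K)\sim12/(K-1)$. To state an exact result valid for all $K$, we measure dilatation along chains of nearly conformal mappings.

\begin{definition}
The \emph{path dilatation} of a quasiconformal mapping $f$ is
\[
K_*(f):=\lim_{\delta\to0}\ \inf\Bigl\{\prod_{i=1}^mK(f_i):\ f=f_m\circ\dots\circ f_1,\ K(f_i)\le1+\delta\Bigr\},
\]
where the $f_i$ map between domains in $\R^n$ and $\inf\emptyset=\infty$.
\end{definition}

We always have $K(f)\le K_*(f)$. Equality holds for all planar mappings, by the Measurable Riemann Mapping Theorem, and for the mapping \eqref{E:radial} in every dimension. If $f$ is the time-one map of a quasiconformal flow with generators $v_t$, then
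\[
\log K_*(f)\le n\int_0^1\operatorname*{ess\,sup}\|Sv_t\|\,dt,
\]
where $Sv$ is the trace-free symmetric part of $Dv$. This follows by applying the usual dilatation estimate for flows \cite{Rei76} on short time intervals.

Our second main result is Conjecture \ref{C:gehring} in $\R^4$ for the path dilatation.

\begin{theorem}\label{T:main2}
Let $K>1$ and let $f:\Omega\to\Omega'$ be a quasiconformal mapping in $\R^4$ with $K_*(f)\le K$. Then $f\in W^{1,p}_{loc}$ for every $p<4/(1-K^{-1/3})$. This range is best possible.
\end{theorem}

As an application we obtain the four-dimensional form of Theorem \ref{T:astala} and of the distortion bounds in \cite{FRY23,MY26}. Here $\dim$ is any one of the Hausdorff, packing, upper Minkowski, quasi-Assouad and Assouad dimensions; see \cite{Fr21} for the definitions.

\begin{corollary}\label{C:dim}
Let $f:\R^4\to\R^4$ be quasiconformal and let $E\subset\R^4$ be bounded, with $\dim E>0$.
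\begin{enumerate}[\normalfont(i)]
\item If $K_*(f)\le K$, then
\[
K^{-1/3}\Bigl(\frac1{\dim E}-\frac14\Bigr)\le\frac1{\dim f(E)}-\frac14\le K^{1/3}\Bigl(\frac1{\dim E}-\frac14\Bigr).
\]
\item For each $\gamma\in(0,3)$ there is $\delta>0$ such that, whenever $K(f)\le K\le1+\delta$, the same inequalities hold with $K^{\pm1/\gamma}$ in place of $K^{\pm1/3}$.
\end{enumerate}
The constants in {\rm(i)} are best possible for every $K$.
\end{corollary}

We do not settle Conjecture \ref{C:gehring} for arbitrary mappings with a fixed $K>1$. Moreover, the algebraic step of our proof, Lemma \ref{L:algebra}, is specific to four variables.

\begin{question}
Is $p(n,K)\sim n(n-1)/(K-1)$ as $K\to1$ for every $n\ge5$?
\end{question}

Section \ref{S:prelim} collects the known results that we use. Section \ref{S:linear} contains the main new ingredient, a sharp exponential estimate for the divergence of a vector field. We transfer it to mappings and prove Theorem \ref{T:main1} in Section \ref{S:main1}. Theorem \ref{T:main2} is proved in Section \ref{S:main2}, and Corollary \ref{C:dim} in Section \ref{S:dim}.

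\section{Preliminaries}\label{S:prelim}

From now on $n=4$. We write $|X|$ for the Hilbert--Schmidt norm of a matrix, and $C$ for constants that may change from line to line.

\subsection{Vector fields}

For a vector field $v$, set
\[
\theta(v):=\tfrac14\dv v,\qquad Sv:=\tfrac12(Dv+Dv^T)-\theta(v)I.
\]
Note that $\|Sv\|\le|Dv|$. The identity $\Delta v+\frac12\nabla\dv v=2\dv Sv$ is a strongly elliptic system with constant coefficients. The interior Campanato estimates for such systems (see e.g.\ \cite{GM12}) give the following.

\begin{proposition}\label{P:BMO}
There is an absolute constant $C$ such that, for every ball $B$ and every $v\in W^{1,2}(2B,\R^4)$,
\[
\|Dv\|_{BMO(B)}\le C\Bigl(\operatorname*{ess\,sup}_{2B}\|Sv\|+\av{|Dv|^2}_{2B}^{1/2}\Bigr).
\]
\end{proposition}

\subsection{Stability in Liouville's theorem}

We use the following theorem from \cite{Re76}, see also \cite[Chapter 4]{Re94}.

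\begin{theorem}[Reshetnyak]\label{T:resh}
There are absolute constants $\delta_0,C>0$ with the following property. If $B\subset\R^4$ is a ball of radius $r$ and $f$ is $K$-quasiconformal on $2B$, with $K\le1+\delta_0$, then there is a M\"obius transformation $\varphi$ such that
\[
\av{|D(\varphi\circ f)-I|^8}_B^{1/8}\le C\log K,\qquad \sup_{x\in B}|\varphi\circ f(x)-x|\le Cr\log K.
\]
\end{theorem}

The second estimate follows from the first by Morrey's inequality, after a translation.

\subsection{The Hessian equation}

For a symmetric $4\times4$ matrix $A$, let $\sigma_k=\sigma_k(A)$ be the $k$-th elementary symmetric function of its eigenvalues. Put
\[
\Gamma:=\{A:\sigma_1(A)>0,\ \sigma_2(A)>0\},\qquad \T:=\R^4/\Z^4.
\]
For $u\in C^\infty(\T)$ and $A=I+D^2u$, integration by parts gives
\begin{equation}\label{E:means}
\int_\T\sigma_1(A)=4,\qquad\int_\T\sigma_2(A)=6.
\end{equation}

\begin{theorem}\label{T:hessian}
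If $h\in C^\infty(\T)$ is positive and $\int_\T h=6$, then there exists $u\in C^\infty(\T)$ such that $I+D^2u\in\Gamma$ and $\sigma_2(I+D^2u)=h$ everywhere.
\end{theorem}

Hessian equations on closed manifolds of nonnegative curvature were solved by Li \cite{Li90}. The statement above is also a special case of the theorem of Dinew and Ko\l odziej \cite{DK17}: on a compact K\"ahler manifold, the complex Hessian equation with smooth, positive, normalized right-hand side has a smooth admissible solution, unique up to a constant. Indeed, on $\mathbb C^4/(\Z^4+i\Z^4)$ with data $h(\operatorname{Re}z)$, uniqueness forces the solution to depend only on $\operatorname{Re}z$.

We also need the \emph{Newton tensor}
\[
N(A):=\sigma_2I-\sigma_1A+A^2,
\]
which is the gradient of $\sigma_3$ at $A$. On an eigenvector of $A$ it acts as multiplication by the second symmetric function of the other three eigenvalues. In particular $\tr N(A)=2\sigma_2$. It is classical \cite{Rl73} that
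\begin{equation}\label{E:divfree}
\dv N(I+D^2u)=0\qquad(u\in C^\infty(\T)).
\end{equation}

\section{A sharp exponential estimate for vector fields}\label{S:linear}

The linearization of \eqref{E:qc} at the identity is a bound on $\|Sv\|$, and the linearization of $\log J_f$ is $\dv v$. The infinitesimal form of Theorem \ref{T:main1} is therefore the following.

\begin{theorem}\label{T:linear}
There is an absolute constant $C$ such that, if $v\in W^{1,1}(\T,\R^4)$ and $\|Sv\|\le1$ a.e., then
\[
\int_\T e^{\gamma\theta(v)}\le\frac{C}{3-\gamma}\qquad(0<\gamma<3).
\]
\end{theorem}

\begin{remark}
For $v(x)=-\frac43x\log|x|$, the eigenvalues of $Sv$ are $\frac13,\frac13,\frac13,-1$, and $e^{3\theta(v)}$ is a multiple of $|x|^{-4}$. This explains the number $3$.
\end{remark}

We argue by duality, as Gehring and Reich \cite{GR66} did in the plane with the Beurling transform. Here we test $Dv$ against the Newton tensor of a solution of the Hessian equation. Two lemmas estimate the size of that tensor.

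Let $A\in\Gamma$ have eigenvalues $a\ge b\ge c\ge d$. Since $\sigma_1^2=|A|^2+2\sigma_2>a^2$, we have $b+c+d>0$. Hence any three of the eigenvalues have a positive sum, and $b>0$. Define
\begin{align*}
W(A)&:=\max\{|ab-cd|,\,|ac-bd|,\,|bc-ad|\},\\
G(A)&:=-\frac{b^2}2+b\sigma_1-\frac{\sigma_3}b+\frac{\sigma_4}{2b^2}.
\end{align*}

\begin{lemma}\label{L:algebra}
Let $A\in\Gamma$. Then:
\begin{enumerate}[\normalfont(i)]
\item $|\tr(N(A)X)|\le2W(A)$ for every trace-free symmetric $X$ with $\|X\|\le1$;
\item $3W(A)\le2G(A)+3\sigma_2(A)$;
\item $b^2\le4W(A)+\sigma_2(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Work in an orthonormal eigenbasis of $A$. The diagonal of $X$ lies in the set $\{x\in[-1,1]^4:\sum x_i=0\}$, whose extreme points are the permutations of $(1,1,-1,-1)$. Let $N_a,\dots,N_d$ be the diagonal entries of $N(A)$. Then
\[
N_c+N_d=2ab+(a+b)(c+d),\qquad N_a+N_b=2cd+(a+b)(c+d).
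\]
The difference is $2(ab-cd)$. The other two splittings are treated in the same way, and (i) follows.

(ii) By homogeneity we may assume that $b=1$. Then $c+d>-1$, so $c>-\frac12$. Put
\[
w_1:=a-cd,\qquad w_2:=ac-d,\qquad w_3:=c-ad.
\]
The three sums
\[
w_1+w_2=(a-d)(1+c),\quad w_1+w_3=(a+c)(1-d),\quad w_2+w_3=(a+1)(c-d)
\]
are nonnegative, so $W=\max\{w_1,w_2,w_3\}$. Moreover,
\[
w_1-w_2=(a+d)(1-c),\qquad w_3-w_2=-(a-1)(c+d).
\]
If $a+d\ge0$, then $w_2\le w_1$. Otherwise $c+d<0$ and $w_2\le w_3$. Thus $W=\max\{w_1,w_3\}$.

Let $e_1,e_2,e_3$ be the elementary symmetric functions of $a,c,d$. Then
\[
\sigma_2=e_1+e_2,\qquad 2G=1+2e_1-2e_2-e_3.
\]
Put $x:=1+2(a+d)+ad$ and $y:=1+2(c+d)+cd$. Expanding gives
\begin{align*}
2G-3w_3&=(1-c)x, & \sigma_2&=x-(1-c)(1+a+d),\\
2G-3w_1&=(1-a)y, & \sigma_2&=y+(a-1)(1+c+d).
\end{align*}
The first line shows that $x\ge\sigma_2>0$, and hence that $3w_3\le2G$. If $y\le0$, the second line gives $3w_1\le2G$.

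Suppose that $y>0$. The numbers $1-c$ and $1-d$ are nonnegative with sum less than $3$. Hence
\[
y-3(1+c+d)=(1-c)(1-d)-3<0,
\]
and therefore
\[
3w_1-2G=(a-1)y\le3(a-1)(1+c+d)\le3\sigma_2.
\]
This proves (ii).

(iii) Again let $b=1$. If $d>0$, then $\sigma_2\ge1$. If $d\le0$, then $2W\ge(a+c)(1-d)\ge\frac12$.
\end{proof}

The next lemma bounds the integral of $G$. Counting critical points in order to estimate integrals of Hessian determinants is an idea of \v Sver\'ak \cite{Sv92}. Guerra \cite{Gu26} recently compared minima with saddle points to treat the planar Burkholder function on symmetric matrices. The integration over the parameter $t$ below is in the spirit of Baernstein and Montgomery-Smith \cite{BM97}.

\begin{lemma}\label{L:morse}
Let $u\in C^\infty(\T)$ and suppose that $A:=I+D^2u$ lies in $\Gamma$ everywhere. Let $b$ be the second largest eigenvalue of $A$. Then
\[
\int_\T G(A)\le\int_\T\sigma_2(A)\log b .
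\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{E:morse}
\int_{\{x\in\T:\,b(x)<t\}}\det(tI-A)\le(t-1)_+^4\qquad(t>0,\ t\ne1).
\end{equation}
Define $\psi(x):=\frac12(t-1)|x|^2-u(x)$ on $\R^4$, so that $D^2\psi=tI-A$. The map $\nabla\psi$ is proper. By Sard's theorem, for almost every $y$ the function $\psi_y(x):=\psi(x)-y\cdot x$ has finitely many critical points, all nondegenerate. Let $m_i(y)$ be the number of those of index $i$.

At a point where $D^2\psi$ is invertible, we have $b<t$ if and only if its index is $0$ or $1$. Also $\nabla\psi(x+k)=\nabla\psi(x)+(t-1)k$ for $k\in\Z^4$. By the area formula, the left side of \eqref{E:morse} therefore equals
\[
\int_{(t-1)[0,1]^4}\bigl(m_0(y)-m_1(y)\bigr)\,dy .
\]

Consider a Morse function on $\R^4$ that tends to $+\infty$ at infinity and has finitely many critical points, $n_i$ of them of index $i$. Its high sublevel sets are deformation retracts of $\R^4$. The Morse inequalities \cite[\S5]{Mi63} give
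\[
n_0-n_1\le1,\qquad n_0-n_1+n_2\ge1,\qquad n_0-n_1+n_2-n_3+n_4=1 .
\]
The last two relations imply that $n_4\le n_3$. If $t>1$, we apply the first relation to $\psi_y$ and get $m_0-m_1\le1$. If $t<1$, we apply $n_4\le n_3$ to $-\psi_y$ and get $m_0-m_1\le0$. This proves \eqref{E:morse}.

Now multiply \eqref{E:morse} by $t^{-3}$ and integrate over $0<t<R$, where $R>\max b$. Fubini's theorem applies because $\min b>0$. As $R\to\infty$, we have uniformly on $\T$
\[
\int_b^R\frac{\det(tI-A)}{t^3}\,dt=\frac{R^2}2-\sigma_1R+\sigma_2\log R+G(A)-\sigma_2\log b+O(1/R).
\]
Since $G(I)=0$, the same formula for $A=I$ reads
\[
\int_1^R\frac{(t-1)^4}{t^3}\,dt=\frac{R^2}2-4R+6\log R+O(1/R).
\]
By \eqref{E:means}, the unbounded terms cancel after integration over $\T$. Letting $R\to\infty$ proves the lemma.
\end{proof}

We can now prove Theorem \ref{T:linear}.

\begin{proof}
Mollification preserves the condition $\|Sv\|\le1$. By Fatou's lemma we may thus assume that $v$ is smooth. Put
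\[
\theta:=\theta(v),\qquad Z:=\int_\T e^{\gamma\theta},\qquad h:=6e^{\gamma\theta}/Z .
\]
Let $u$ be given by Theorem \ref{T:hessian}, and let $A:=I+D^2u$. By \eqref{E:divfree} and Lemma \ref{L:algebra}(i),
\[
0=\int_\T\tr(N(A)Dv)=\int_\T\bigl(2h\theta+\tr(N(A)Sv)\bigr)\ge2\int_\T h\theta-2\int_\T W(A).
\]
On the other hand, Lemma \ref{L:algebra}(ii) and Lemma \ref{L:morse} give
\[
3\int_\T W(A)\le\int_\T h\log b^2+18 .
\]
Let $\kappa:=(3-\gamma)/4$. From $\log x\le\kappa x+\log(1/\kappa)$ and Lemma \ref{L:algebra}(iii), we get
\[
h\log b^2\le h\log h+4\kappa W(A)+\bigl(\kappa+\log(1/\kappa)\bigr)h .
\]
Since $3-4\kappa=\gamma$ and $\kappa<1$, these three estimates yield
\[
\gamma\int_\T h\theta\le\gamma\int_\T W(A)\le\int_\T h\log h+24+6\log(1/\kappa).
\]
But $\int_\T h\log h=\gamma\int_\T h\theta+6\log(6/Z)$. Hence $Z\le6e^4/\kappa$, as required.
\end{proof}

\section{Proof of Theorem \ref{T:main1}}\label{S:main1}

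In this section we write
\[
\eps:=\tfrac14\log K,
\]
and we assume that $\eps>0$ is smaller than a suitable absolute constant. We must pass from mappings to periodic vector fields with an arbitrarily small loss in the bound on $\|Sv\|$. The first lemma produces the vector field.

\begin{lemma}\label{L:normal}
Let $B$ be a ball of radius $r$ and let $f:\eps^{-1}B\to\R^4$ be $K$-quasiconformal. Then there are $v\in W^{1,8}(B,\R^4)$ and $c_0>0$ such that, with an absolute constant $C$,
\begin{enumerate}[\normalfont(i)]
\item $\av{|Dv|^8}_B\le C$ and $\sup_B|v|\le Cr$;
\item $\|Sv\|\le1+C\eps|Dv|^2$ a.e.\ in $B$;
\item $e^{-C\eps}J_f\le c_0\det(I+\eps Dv)\le e^{C\eps}J_f$ a.e.\ in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $B$ is the unit ball. Let $m$ be the largest integer with $2^{m+1}\le1/\eps$. For $0\le j\le m$, let $\varphi_j$ be the M\"obius transformation given by Theorem \ref{T:resh} for $B_j:=2^jB$. Define $v$ by $\varphi_0\circ f(x)=x+\eps v(x)$. Then (i) holds.

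The singular values of $I+\eps Dv$ satisfy \eqref{E:qc}, that is,
\[
\Bigl|\log\lambda_i-\frac14\sum_k\log\lambda_k\Bigr|\le\eps\qquad(1\le i\le4).
\]
Let $\mu_1\ge\dots\ge\mu_4$ be the eigenvalues of the symmetric part of $Dv$. Where $\eps|Dv|\le\frac14$, we have $\log\lambda_i=\eps\mu_i+O(\eps^2|Dv|^2)$, and (ii) follows. At the remaining points, $\|Sv\|\le|Dv|\le4\eps|Dv|^2$.

For (iii) we show that $\varphi_0(\infty)$ is far away. Put $\kappa_j:=2^j/|\varphi_j(\infty)|$. By degree theory, $\varphi_j\circ f(B_j)$ contains $\frac34B_j$. Since $f$ omits $\infty$, it follows that $\kappa_j\le\frac43$.

For $j<m$, consider the M\"obius transformation
\[
\psi_j(y):=2^{-j}\varphi_j\circ\varphi_{j+1}^{-1}(2^jy).
\]
Both $\varphi_j\circ f$ and $\varphi_{j+1}\circ f$ are within $C\eps2^j$ of the identity on $B_j$. Hence $\psi_j$ moves each point of $\frac12B$ by at most $C\eps$. Near the identity, the values at finitely many suitable points of $\frac12B$ embed the M\"obius group smoothly. So $\psi_j$ moves every point of $\R^4\cup\{\infty\}$ by at most $C\eps$ in the chordal metric.

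Now $\psi_j$ sends $2^{-j}\varphi_{j+1}(\infty)$ to $2^{-j}\varphi_j(\infty)$, and $1/|y|$ is chordally Lipschitz on $\{|y|\ge\frac34\}$. Therefore
\[
\kappa_j\le\tfrac12\kappa_{j+1}+C\eps .
\]
As $2^{-m}\le4\eps$, we obtain $\kappa_0\le C\eps$. The Jacobian of $\varphi_0^{-1}$ is either constant or a multiple of $|y-\varphi_0(\infty)|^{-8}$. Its logarithm thus oscillates by at most $C\eps$ on $2B$, and (iii) follows from the chain rule.
\end{proof}

The second lemma removes the error term in (ii). It is a variant of M\"uller's sharp truncation theorem \cite{Mu99}.

\begin{lemma}\label{L:trunc}
Let $(u_k)$ be bounded in $W^{1,8}(\T,\R^4)$. Suppose that $\|Su_k\|\le L+w_k$ a.e., where $w_k\ge0$ and $w_k\to0$ in $L^1(\T)$. Then there are $\tilde u_k\in W^{1,8}(\T,\R^4)$ such that
\[
\operatorname*{ess\,sup}\|S\tilde u_k\|\le L+o(1),\qquad|\{D\tilde u_k\ne Du_k\}|\to0 .
\]
\end{lemma}

\begin{proof}
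Choose $s_k\in(0,\frac12)$ with $s_k\to0$ and $s_k^{-5}\|w_k\|_1\to0$. We drop the index $k$ and regard all functions as periodic on $\R^4$. Let $M$ be the centered maximal operator, and consider the closed periodic set
\[
F:=\{M(|Du|^8)\le s^{-2},\ Mw\le s^5\}.
\]
By the weak-type inequality, $|\T\setminus F|\to0$. In particular $F\neq\emptyset$ for large $k$. Let $\mathbb B$ be the unit ball, and define
\[
r(x):=s\dist(x,F),\qquad\tilde u(x):=\frac1{|\mathbb B|}\int_{\mathbb B}u(x+r(x)z)\,dz .
\]
The maps $x\mapsto x+r(x)z$ are uniformly bi-Lipschitz. Hence $\tilde u\in W^{1,8}$, and
\[
D\tilde u(x)=\frac1{|\mathbb B|}\int_{\mathbb B}Du(x+r(x)z)\bigl(I+z\otimes\nabla r(x)\bigr)\,dz\qquad\text{a.e.}
\]
On $F$ we have $\tilde u=u$. So $D\tilde u=Du$ and $\|S\tilde u\|\le L+s^5$ a.e.\ on $F$.

If $x\notin F$, then $B':=B(x,r(x))$ lies in a ball of radius $2r(x)/s$ centered on $F$. Hence $\av{w}_{B'}\le16s$ and $\av{|Du|^8}_{B'}\le16s^{-6}$. Since $|\nabla r|\le s$, we get
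\[
\|S\tilde u(x)\|\le\av{\|Su\|}_{B'}+s\av{|Du|}_{B'}\le L+16s+2s^{1/4}.\qedhere
\]
\end{proof}

The next lemma is where Theorem \ref{T:linear} enters.

\begin{lemma}\label{L:core}
Let $\gamma\in(0,3)$. For every sufficiently large $T$ there is $\delta>0$ with the following property. Let $1<K\le1+\delta$, let $Q$ be a cube, and let $f:\eps^{-2}Q\to\R^4$ be $K$-quasiconformal. If $E\subset Q$ has positive measure and
\[
\av{J_f}_E\ge K^T\av{J_f}_Q,
\]
then $|E|\le e^{-\gamma T}|Q|$.
\end{lemma}

\begin{proof}
We may take $Q=[-\frac12,\frac12]^4$. Fix $\gamma_1\in(\gamma,3)$ and $\eta>0$ with $(1+2\eta)\gamma_1<3$. Let $R>3$ be a large number, to be chosen in terms of $\eta$ only.

Suppose that the conclusion fails for some $T$. Then there are $\eps_k\to0$, mappings $f_k$ and sets $E_k$ satisfying the hypotheses, with $|E_k|>e^{-\gamma T}$. We shall bound $T$ in terms of $\gamma,\gamma_1$ and $\eta$.

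For large $k$, Lemma \ref{L:normal} applies to $f_k$ and $B:=B(0,4R)$, and gives fields $v_k$. These satisfy $\|Sv_k\|\le1+w_k$, where $w_k:=C\eps_k|Dv_k|^2\to0$ in $L^1(B)$. After passing to a subsequence, $v_k\to v$ uniformly and weakly in $W^{1,8}(B)$. By convexity, $\|Sv\|\le1$ a.e.\ and $\av{|Dv|^8}_B\le C$.

We first cut off these fields. By Proposition \ref{P:BMO}, the $BMO$ norm of $Dv$ on $B(0,2R)$ is bounded independently of $R$. Let $\ell$ be the affine field determined by
\[
\av{v-\ell}_Q=0,\qquad D\ell=\av{Dv-Sv}_Q .
\]
Then $S\ell=0$ and $\theta(\ell)=\av{\theta(v)}_Q$. The mean of $D(v-\ell)$ over $Q$ has operator norm at most $1$. By the John--Nirenberg inequality, its $L^8$ mean over $B(0,r)$ is at most $C\log r$ for $3\le r\le R$. Morrey's inequality now gives
\[
|v(x)-\ell(x)|\le C_1|x|\log|x|\qquad(3\le|x|\le R),
\]
with an absolute constant $C_1$.

Choose $R$ so that $\Lambda:=\log\log R-\log\log3>C_1/\eta$. Define $\chi(x):=1$ for $|x|\le3$, $\chi(x):=0$ for $|x|\ge R$, and
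\[
\chi(x):=\Lambda^{-1}(\log\log R-\log\log|x|)\qquad(3<|x|<R).
\]
On this annulus $|\nabla\chi|=1/(\Lambda|x|\log|x|)$. Hence, for large $k$, the fields $u_k:=\chi\,(v_k-\ell)$ satisfy
\[
\|Su_k\|\le\chi\|Sv_k\|+|\nabla\chi|\,|v_k-\ell|\le1+\eta+w_k .
\]

Regard the $u_k$ as fields on the torus $\R^4/(2R\Z)^4$. They are bounded in $W^{1,8}$. By scaling, Lemma \ref{L:trunc} and Theorem \ref{T:linear} hold on this torus. Apply the former to $u_k$, and then the latter to $\tilde u_k/(1+2\eta)$ with exponent $(1+2\eta)\gamma_1$. We obtain sets $Z_k$ with $|Z_k|\to0$ such that
\[
\int_{Q\setminus Z_k}e^{\gamma_1\theta(u_k)}\le C_2,
\]
where $C_2$ depends only on $\gamma_1$ and $\eta$. Now use Jensen's inequality on $E_k\setminus Z_k$. Since $|E_k|>e^{-\gamma T}$ and $\theta(u_k)$ is bounded in $L^2$, the sets $Z_k$ do not contribute in the limit, and
\begin{equation}\label{E:upper}
\limsup_{k\to\infty}\av{\theta(u_k)}_{E_k}\le\frac{\gamma T+\log C_2}{\gamma_1}.
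\end{equation}

We next bound the same quantity from below. We have
\[
\det(I+\eps_kDv_k)=1+4\eps_k\theta(v_k)+O\bigl(\eps_k^2(1+|Dv_k|^4)\bigr).
\]
As $|E_k|$ is bounded below, it follows for both $X=E_k$ and $X=Q$ that
\[
\log\av{\det(I+\eps_kDv_k)}_X=4\eps_k\bigl(\av{\theta(v_k)}_X+o(1)\bigr).
\]
By hypothesis, $\av{J_{f_k}}_{E_k}\ge e^{4\eps_kT}\av{J_{f_k}}_Q$. With Lemma \ref{L:normal}(iii), this gives
\[
\av{\theta(v_k)}_{E_k}-\av{\theta(v_k)}_Q\ge T-C-o(1).
\]
On $Q$ we have $\theta(u_k)=\theta(v_k)-\av{\theta(v)}_Q$, so the left side equals $\av{\theta(u_k)}_{E_k}+o(1)$. Comparing with \eqref{E:upper}, we find that
\[
(\gamma_1-\gamma)T\le C\gamma_1+\log C_2 .
\]
This is false for large $T$.
\end{proof}

We now prove Theorem \ref{T:main1}, by the stopping-time argument of John and Nirenberg.

\begin{proof}
First let $Q$ be any cube with $\eps^{-2}Q\subset\Omega$, and let $Q'$ be a dyadic child of $Q$. Apply Lemma \ref{L:normal} to the ball circumscribed about $Q$. The means of $\det(I+\eps Dv)$ over $Q$ and over $Q'$ are both $1+O(\eps)$. Hence, for an absolute constant $C_3$,
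\begin{equation}\label{E:child}
\av{J_f}_{Q'}\le K^{C_3}\av{J_f}_Q .
\end{equation}

Fix $\gamma'\in(\gamma,3)$. Choose $T$ so large that Lemma \ref{L:core} holds for $\gamma'$ and that $\gamma(T+C_3)<\gamma'T$. Let $\delta$ be given by that lemma, and let $1<K\le1+\delta$.

Let $Q$ satisfy $\eps^{-2}Q\subset\Omega$. Every subcube of $Q$ has the same property. Put $\mathcal Q_0:=\{Q\}$. Given $\mathcal Q_m$, let $\mathcal Q_{m+1}$ consist, for each $P\in\mathcal Q_m$, of the maximal dyadic subcubes $P'\subset P$ with
\[
\av{J_f}_{P'}>K^T\av{J_f}_P .
\]
By Lemma \ref{L:core}, the union of these subcubes of $P$ has measure at most $e^{-\gamma'T}|P|$. By maximality and \eqref{E:child}, each of them satisfies $\av{J_f}_{P'}\le K^{T+C_3}\av{J_f}_P$.

Let $U_m$ be the union of the cubes in $\mathcal Q_m$. Then $|U_m|\le e^{-\gamma'Tm}|Q|$. By the Lebesgue differentiation theorem,
\[
J_f\le K^{(T+C_3)(m+1)}\av{J_f}_Q\qquad\text{a.e.\ on }U_m\setminus U_{m+1}.
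\]
Since $K^q=e^\gamma$, we conclude that
\[
\av{J_f^{\,q}}_Q\le\av{J_f}_Q^{\,q}\sum_{m\ge0}e^{\gamma(T+C_3)(m+1)-\gamma'Tm}.
\]
The series converges, and its sum depends only on $\gamma$. This is \eqref{E:RH}.

Finally, $\|Df\|^4\le KJ_f$, so $p(4,K)\ge4\gamma/\log K$ for $K\le1+\delta$. The mapping \eqref{E:radial} gives $p(4,K)\le4/(1-K^{-1/3})$, which is asymptotic to $12/\log K$. Letting $K\to1$ and then $\gamma\to3$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{T:main2}}\label{S:main2}

The exponents of volume distortion multiply under composition. This turns the first-order statement of Theorem \ref{T:main1} into an exact one.

\begin{lemma}\label{L:factor}
Let $K_*(f)\le K$ and $0<\alpha<K^{-1/3}$. Then $f=f_m\circ\dots\circ f_1$, where each $f_i$ is quasiconformal with $J_{f_i}\in L^{q_i}_{loc}$, $q_i>1$, and
\[
\prod_{i=1}^m\Bigl(1-\frac1{q_i}\Bigr)\ge\alpha .
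\]
If $\Omega=\R^4$, then each $f_i$ maps $\R^4$ onto itself and satisfies \eqref{E:RH} on all cubes, with exponent $q_i$.
\end{lemma}

\begin{proof}
Choose $0<\gamma'<\gamma<3$ and $K'>K$ with $(K')^{-1/\gamma'}\ge\alpha$. Take $\delta$ so small that Theorem \ref{T:main1} holds for $\gamma$ and that
\begin{equation}\label{E:elementary}
1-\frac{\log t}{\gamma}\ge t^{-1/\gamma'}\qquad(1\le t\le1+\delta).
\end{equation}
By the definition of $K_*$, we can factor $f$ into $K_i$-quasiconformal mappings $f_i$ with $1<K_i\le1+\delta$ and $\prod K_i\le K'$. Now take $q_i:=\gamma/\log K_i$, and apply Theorem \ref{T:main1} and \eqref{E:elementary}. For the last assertion, recall that the image of $\R^4$ under a quasiconformal mapping is $\R^4$.
\end{proof}

We can now prove Theorem \ref{T:main2}.

\begin{proof}
Let $0<\alpha<K^{-1/3}$, and factor $f$ as in Lemma \ref{L:factor}. By H\"older's inequality, $|f_i(E)|\le C|E|^{1-1/q_i}$ for Borel subsets $E$ of any fixed compact set. Composing these estimates, we find for each compact $X\subset\Omega$ a constant $C$ such that
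\[
\int_EJ_f=|f(E)|\le C|E|^\alpha\qquad(E\subset X).
\]
Taking $E=\{x\in X:J_f(x)>t\}$ gives $|E|\le Ct^{-1/(1-\alpha)}$. Hence $Df\in L^p(X)$ for all $p<4/(1-\alpha)$. It remains to let $\alpha\to K^{-1/3}$.

For sharpness, note that the mapping \eqref{E:radial} is the $m$-th iterate of the radial stretching with dilatation $K^{1/m}$. Its path dilatation is therefore $K$, and it does not belong to $W^{1,p}_{loc}$ for $p=4/(1-K^{-1/3})$.
\end{proof}

\section{Applications to dimension distortion}\label{S:dim}

The passage from \eqref{E:RH} to dimension estimates is known, see \cite{GV73,Ka00,CGT23}. We include the counting argument because we need it for an individual mapping. We use the convention $1/0=\infty$.

\begin{lemma}\label{L:dim}
Let $f:\R^4\to\R^4$ be quasiconformal, and suppose that \eqref{E:RH} holds on all cubes for some $q>1$. Then, for every bounded set $E$,
\[
\frac1{\dim f(E)}-\frac14\ge\Bigl(1-\frac1q\Bigr)\Bigl(\frac1{\dim E}-\frac14\Bigr).
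\]
\end{lemma}

\begin{proof}
For Hausdorff dimension this is the Gehring--V\"ais\"al\"a estimate for quasiconformal mappings in $W^{1,4q}_{loc}$, see \cite[\S3]{Ty26}. For the other dimensions we may assume that $\dim E<4$. Let $\dim E<s<4$, and put
\[
s':=\frac{4qs}{s+4(q-1)},\qquad\text{so that}\qquad\frac1{s'}-\frac14=\Bigl(1-\frac1q\Bigr)\Bigl(\frac1s-\frac14\Bigr).
\]

Let $Q$ be a cube and let $L\ge1$. Suppose that, for each $m\ge0$, at most $L2^{ms}$ dyadic subcubes of $Q$ of generation $m$ meet $E$. Given $\rho\in(0,1)$, call a dyadic subcube $P$ \emph{large} if it meets $E$ and $|f(P)|>\rho^4|f(Q)|$. By H\"older's inequality and \eqref{E:RH}, there are at most $C\rho^{-4q}2^{-4m(q-1)}$ large cubes of generation $m$. The total number of large cubes is thus at most
\[
\sum_{m\ge0}\min\bigl\{L2^{ms},\,C\rho^{-4q}2^{-4m(q-1)}\bigr\}\le CL\rho^{-s'}.
\]
The set $E\cap Q$ is covered by those children of large cubes that meet $E$ and are not large. By quasisymmetry, $\diam f(P)$ is comparable to $|f(P)|^{1/4}$ for all cubes $P$. Hence $f(E\cap Q)$ is covered by $CL\rho^{-s'}$ sets of diameter at most $C\rho\diam f(Q)$.

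For upper Minkowski dimension, apply this to a single cube containing $E$. The result for packing dimension follows by countable decomposition.

Next let $x\in E$ and $0<r<R<1$. By quasisymmetry, there is a cube $Q$ centered at $x$ with $f(Q)\supset\overline B(f(x),R)$ and $\diam f(Q)\le CR$. Thus $f(E)\cap\overline B(f(x),R)$ is covered by $CL(R/r)^{s'}$ sets of diameter at most $r$. For Assouad dimension we can take $L$ independent of $Q$, and we get $\dim_Af(E)\le s'$.

For quasi-Assouad dimension we can take $L=C_\eta(\diam Q)^{-\eta}$, for any $\eta>0$. Since $f$ is locally H\"older continuous, $\diam Q\ge R^\kappa/C$ for some $\kappa>0$. If $r\le R^{1+\vartheta}$, then $L\le C(R/r)^{\kappa\eta/\vartheta}$. Letting $\eta\to0$ and then $\vartheta\to0$ gives $\dim_{qA}f(E)\le s'$.

In each case we finish by letting $s\to\dim E$.
\end{proof}

We now prove Corollary \ref{C:dim}.

\begin{proof}
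For (i), apply Lemma \ref{L:dim} successively to the factors in Lemma \ref{L:factor}, and let $\alpha\to K^{-1/3}$. This gives the left inequality. For (ii), the left inequality follows from Lemma \ref{L:dim}, Theorem \ref{T:main1} and \eqref{E:elementary}, the last two being used with a slightly larger value of $\gamma$. In both cases the right inequality is the left one for $f^{-1}$, because $K$ and $K_*$ are unchanged under inversion.

For sharpness we use the four-dimensional version of Astala's construction \cite{As94}. Fix $d\in(0,4)$ and let $\alpha\in(0,1)$. Define $d'$ by $4/d'-1=\alpha(4/d-1)$. Choose disjoint balls $B(x_i,r_i)$ in the unit ball, with $r_i<1$ and $\sum_{i\ge1}r_i^4=1$. Keep the first $m$ of them, and put $s_i:=r_i^{4/d-1}$.

Consider the mapping which is the identity outside these $m$ balls and is given on $B(x_i,r_i)$ by
\[
x_i+r_iz\ \mapsto\ x_i+r_i\max\{|z|,s_i\}^{\alpha-1}z .
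\]
It is a similarity of $B(x_i,s_ir_i)$ onto $B(x_i,s_i^\alpha r_i)$. Replace each of these similarities by a rescaled copy of the whole mapping, and iterate. The limit $F_{\alpha,(s_i)}$ is $\alpha^{-3}$-quasiconformal, and by construction
\[
F_{\alpha\beta,(s_i)}=F_{\alpha,(s_i^\beta)}\circ F_{\beta,(s_i)} .
\]
Hence $K_*(F_{\alpha,(s_i)})\le\alpha^{-3}$.

This mapping sends a self-similar Cantor set with ratios $s_ir_i=r_i^{4/d}$ onto one with ratios $s_i^\alpha r_i=r_i^{4/d'}$. For such sets all five dimensions equal the similarity dimension. As $m\to\infty$, the two similarity dimensions tend to $d$ and $d'$. Taking $\alpha=K^{-1/3}$ shows that the constant on the left in (i) cannot be improved. The inverse mappings show the same for the constant on the right.
\end{proof}

\end{document}
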